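# A proof of Milnor's non-local-connectivity conjecture for hyperbolic components of polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H$ be a bounded hyperbolic component in the space of monic centered polynomials of degree $d\ge3$. We prove that $\overline{\mathcal H}$ and $\partial\mathcal H$ are not locally connected unless the maps in $\mathcal H$ have $d-1$ distinct attracting cycles. This was conjectured by Milnor in 2014. In particular, the boundary of the principal cubic component is not locally connected, and neither is the main cubioid.

## 1. Introduction

Let $\mathcal P_d$ be the space of monic centered polynomials of degree $d\geq 3$, and $\mathcal C_d$ its connectedness locus. A hyperbolic component $\mathcal H\subset\mathcal C_d$ has *disjoint type* if its maps have $d-1$ attracting cycles in $\mathbb C$. Milnor [M1] proved that $\overline{\mathcal H}$ and $\partial\mathcal H$ are then semi-algebraic, hence locally connected. He proposed the following.

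> **Non Local Connectivity Conjecture** [M1]. In all other cases, $\partial\mathcal H$ and $\overline{\mathcal H}$ are not locally connected.

### Previous results

* Milnor [M1] proved non-local connectivity for a model, the closure of $\{(c,z): c\text{ inside the main cardioid},\ z\in\operatorname{int}K(z^2+c)\}$. Y. Wang [W] recently proved it for the bundle of filled Julia sets over the Mandelbrot set. These models are related to cubic capture components by a straightening map, which is discontinuous (see [W]).
* Gao, X. Wang and Y. Wang [GWW] proved that if $\mathcal H$ is not of disjoint type, then $\partial \mathcal H$ has Hausdorff dimension $2d-2$. So does the set of points where $\partial\mathcal H$ *is* locally connected.
* Luo [Lu] proved that for $d\ge4$ the component of $z^d$ bumps itself, and that its closure is not a manifold with boundary.
* Cao, X. Wang and Yin [CWY] showed that in certain subfamilies, where the attracting cycles remain superattracting, capture components are bounded by topological spheres.
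* Zhang [Z] described the escaping locus of cubic Lavaurs maps, for a fixed phase, inside the parabolic slice. This is our starting point. We vary the phase instead, and use escaping phases as a barrier.

Two related theorems are Lavaurs' [La], that $\mathcal C_3$ is not locally connected, and Bromberg's [Br], that the space of Kleinian punctured torus groups is not. To my knowledge, Milnor's conjecture had not been proved for any component of any $\mathcal P_d$.

### New results

**Theorem 1.** *If a hyperbolic component $\mathcal H\subset\mathcal C_d$ is not of disjoint type, then neither $\overline{\mathcal H}$ nor $\partial\mathcal H$ is locally connected.*

With Milnor's theorem, this shows that disjoint type, semi-algebraicity of $\partial\mathcal H$, and local connectivity of $\partial\mathcal H$ are equivalent.

We prove a stronger statement. Let $p$ be the period of an attracting cycle that attracts at least two critical points, counted with multiplicity. Let $n_{\mathcal H}$ be the number of attracting fixed points of $f^p$ in $\mathbb C$, for $f\in\mathcal H$. Let $\mathcal H^+$ be the set of $f\in\mathcal C_d$ such that $f^p$ has at least $n_{\mathcal H}$ non-repelling fixed points in $\mathbb C$, counted with multiplicity. This set is closed, so it contains $\overline{\mathcal H}$.

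**Theorem 2.** *Let $\mathcal H\subset \mathcal C_d$ be a hyperbolic component not of disjoint type. Uncountably many $g\in\partial\mathcal H$ have the following property. There are a neighborhood $\mathcal N$ of $g$ and a sequence $g_n\to g$ in $\mathcal H$ such that $g,g_1,g_2,\dots$ lie in pairwise distinct components of $\mathcal H^+\cap\mathcal N$.*

*Proof of Theorem 1.* By Theorem 2, no set between $\overline{\mathcal H}$ and $\mathcal H^+$ is locally connected at $g$. Suppose $g$ had a connected neighborhood $A\subset\mathcal N$ in $\partial\mathcal H$. For large $n$, the segment from $g_n$ to $g$ lies in $\mathcal N$ and first meets $\partial\mathcal H$ at a point of $A$. This connects $g_n$ to $g$ in $\overline{\mathcal H}\cap\mathcal N$, a contradiction. ∎

Theorem 2 has two further consequences. First, every small neighborhood of $g$ meets $\mathcal H$ in infinitely many components, so every such $\mathcal H$ bumps itself, including in degree three. Second, the main cubioid of [BOPT], viewed in $\mathcal P_3$, is not locally connected. Indeed, it contains the closure of the component of $z^3$, and its members have connected Julia sets and a non-repelling fixed point.

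### Outline

Near a parabolic map there is a lifted phase $\sigma$, with $\operatorname{Im}\sigma\ge0$ on $\overline{\mathcal H}$. In §4 we find an external ray that spirals onto the boundary of the parabolic basin. When a free critical orbit is suitably placed, this gives a loop of phases on which either that orbit escapes or $\operatorname{Im}\sigma<0$. The integer translates of the loop are barriers for $\overline{\mathcal H}$.

It remains to find maps of the *given* component inside these barriers. In §§5–6 we push one critical point onto a preimage of a repelling cycle, and then use the minimum principle to reach a parabolic parameter while keeping access from $\mathcal H$. Near that parameter the free critical orbit can be moved a long way with almost no change in the map. In §7 we use this freedom to enter the barriers through hyperbolic maps.

Separating parameters by their phases is an idea from [La, M1], with a counterpart in [Br]. The rescaling in §5 is modeled on Tan Lei's [T].

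## 2. Standard facts

We write $K(f)$ for the filled Julia set and $\mathbb H$ for the upper half-plane. The general reference is [M3].

**(F1)** $\mathcal C_d$ is compact, and each hyperbolic component in it contains a postcritically finite map, its center [M2].

**(F2)** Each attracting cycle with nonzero multiplier, and each cycle of parabolic petals, has a critical point with infinite orbit in its immediate basin. If all critical orbits are finite or converge to attracting or parabolic cycles, there is no irrationally indifferent cycle.

**(F3)** A bounded attracting or parabolic Fatou component $B$, fixed by an iterate $G$, is a Jordan domain [RY]. On $\overline B$, the map $G$ is conjugate to a Blaschke product whose Julia set is the circle. So the iterated preimages in $\overline B$ of any point of $\overline B$, other than a superattracting fixed point, accumulate on all of $\partial B$.

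**(F4)** If $K(f)$ is connected, every repelling periodic point is the landing point of a nonempty finite set of external rays, all periodic. An external ray, or an internal Böttcher ray, that is fixed by an iterate lands at a fixed point of that iterate, which is repelling or has multiplier $1$. In the repelling case the closed ray moves continuously under perturbation [DH, GM]. For internal rays we perturb among maps with the same local degree at the superattracting point, and continue the ray by pullback.

**(F5)** A compact analytic subset of an open set in $\mathbb C^n$ is finite. A holomorphic map between open subsets of $\mathbb C^n$ is open at every point that is isolated in its fiber [C].

**(F6)** A repelling fixed point $x$ of a polynomial $F$, with multiplier $\rho$, has an entire Poincaré function $P$:
$$P(0)=x,\qquad P'(0)=1,\qquad P(\rho\zeta)=F(P(\zeta)).$$
It depends holomorphically on $F$, and is a covering over the complement of the closure of the postcritical set.

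**(F7)** Let $B$ be a Jordan domain, $h$ an entire function, and $W$ a component of $h^{-1}(B)$. If $w\in\partial W$ and $h'(w)\ne0$, then near $w$ we have $W=h^{-1}(B)$ and $\partial W=h^{-1}(\partial B)$. This holds because $h(w)$ has arbitrarily small neighborhoods whose intersection with $B$ is connected.

## 3. Perturbing a parabolic cycle

In §§3–4, $f_*\in\mathcal C_d$ has a point $z_*$ of period $p$ satisfying:

**(P)** *The multiplier $\omega$ is a primitive $q$-th root of unity with $q\ge3$, there are exactly $q$ attracting petals at $z_*$, and no critical orbit contains $z_*$.*

Write $F=f^p$ and $G=F^q$. For $f$ near $f_*$, the point $z_*$ continues to a periodic point $z(f)$ with multiplier $\lambda(f)$. Put
$$\varepsilon=q^2\log(\lambda/\omega),\qquad \sigma=-2\pi i/\varepsilon\in\widehat{\mathbb C}.$$
The function $\sigma$ is continuous, and $\sigma=\infty$ exactly when $\lambda=\omega$. For finite $\sigma$, the numbers $\operatorname{Im}\sigma$ and $1-|\lambda|$ have the same sign. When $|\lambda|<1$, we call a point *attracted* if its orbit converges to the cycle of $z(f)$.

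Part (a) below is Lavaurs' theorem, and the method is classical [La, D, S, O]. We include a proof to obtain exactly the uniformity we need.

**Proposition 3.** *Let $B$ be a component of the immediate basin at $z_*$. There are an attracting Fatou coordinate $\phi:B\to\mathbb C$, an entire extension $\psi$ of an inverse repelling Fatou coordinate at $z_*$, and an integer $k_0\ge0$, with*
$$\phi\circ G_*=\phi+1,\qquad \psi(w+1)=G_*(\psi(w)),$$
*such that $\psi$ maps an upper half-plane into $B$ and $\phi(\psi(w))-w$ is bounded there. Moreover, let $f_i\to f_*$ and $y_i\to y\in B$, with $\sigma_i=\sigma(f_i)$ finite.*

*(a) If $n_i\to+\infty$ are integers and $\sigma_i+n_i\to\tau\in\mathbb C$, then $F_i^{qn_i+k_0}(y_i)\to\psi(\phi(y)+\tau)$.*

*(b) For each $\eta>0$ there is $M(\eta)$, independent of the sequences, with the following property. If $\operatorname{Re}\sigma_i\le0$, $\operatorname{Im}\sigma_i\ge\eta$ and $\operatorname{Im}\phi(y)>M(\eta)$, then $y_i$ is attracted under $f_i$ for large $i$.*

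*(c) If $\operatorname{Re}\sigma_i\le0$ and $\operatorname{Im}\sigma_i\to+\infty$, then $y_i$ is attracted under $f_i$ for large $i$.*

*Proof.* **Coordinates.** Removing nonresonant terms gives a local coordinate $h$ at $z(f)$, holomorphic in $f$, in which
$$F(h)=\lambda h\bigl(1+A_1h^q+A_2h^{2q}+O(h^{3q})\bigr).$$
By (P), $A_1\neq0$. Put $Z=-1/(\kappa h^q)$ for a suitable $\kappa=\kappa(f)\ne0$. One step of $G$ then changes $Z$ to
$$Z'=e^{-\varepsilon}Z+1+\gamma/Z+O(|Z|^{-2}),\tag{1}$$
where $\gamma=\gamma(f)$ is holomorphic and the error is uniform. Normalize $\phi$ by $\phi=Z-\gamma_*\log Z+o(1)$ in the petal in $B$.

Below, $R$ is large and $f$ is close to $f_*$, depending on $R$. Then
$$|Z'-Z-1|\le\tfrac14\qquad\text{for } R<|Z|\le 1/(10|\varepsilon|).\tag{2}$$

**An approximate Fatou coordinate.** Let $S=1/\varepsilon+O(1)$ solve $S=e^{-\varepsilon}S+1+\gamma/S$. In all three cases, every limit of $S/|S|$ lies in the closed third quadrant. Define
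$$\mathcal D=\{|Z|>R,\ |Z-S|>|S|/2\}\setminus[0,S],$$
$$\Phi(Z)=-\frac1\varepsilon\log\Bigl(1-\frac ZS\Bigr)+\beta\log\Bigl(\frac1Z-\frac1S\Bigr),\qquad \beta=\frac{\gamma}{\varepsilon(S+\gamma)}.$$
The second logarithm is single-valued off $[0,S]$. We take the branch close to $0$ at $Z=1$; its imaginary part is uniformly bounded. With the principal branch of the first logarithm, $\Phi(Z)\to Z-\gamma_*\log Z$ as $f\to f_*$.

By (1),
$$Z'-S=(Z-S)\Bigl(e^{-\varepsilon}-\frac{\gamma}{SZ}\Bigr)+O(|Z|^{-2}).\tag{3}$$
Hence, on $\mathcal D$,
$$\log\frac{Z'-S}{Z-S}=-\varepsilon-\frac{e^\varepsilon\gamma}{SZ}+O\Bigl(\frac{|\varepsilon|}{|Z|^{2}}\Bigr),\qquad \log\frac{Z'}Z=-\varepsilon+\frac{e^\varepsilon}Z+O(|Z|^{-2}).$$
The choice of $\beta$ cancels the terms in $1/Z$. So $\Phi$ increases by $1+O(|Z|^{-2})$ along the segment $[Z,Z']$.

Suppose the polygon through an orbit $Z_0,\dots,Z_n$ lies in $\mathcal D$. Cut the orbit into blocks of length at most $N_\varepsilon=\lfloor1/(100|\varepsilon|)\rfloor$, using as few as possible. In one block, the terms with $|Z_j|\ge1/(20|\varepsilon|)$ contribute $O(|\varepsilon|)$ to $\sum|Z_j|^{-2}$. From the first smaller term to the end of the block, (2) applies. The real parts then increase by at least $3/4$ at each step, so these terms contribute $O(1/R)$. Continuing $\Phi$ along the polygon, we obtain
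$$|\Phi(Z_n)-\Phi(Z_0)-n|\le\frac CR(1+n|\varepsilon|),\tag{4}$$
with $C$ independent of $R$ and $f$.

**Proof of (b) and (c).** Put $\nu=-\varepsilon/|\varepsilon|$. Then $\operatorname{Re}\nu=|\varepsilon|\operatorname{Im}\sigma/2\pi>0$ and $\operatorname{Im}\nu\le0$. The function
$$L(Z)=\operatorname{Re}(\nu\Phi(Z))=\frac1{|\varepsilon|}\log\Bigl|1-\frac ZS\Bigr|+O(\log|Z|)$$
is single-valued on $\mathcal D$.

We claim that if $Z\in\mathcal D$ and $[Z,Z']\not\subset\mathcal D$, then $L(Z)\le3R$. By (1), such a $Z$ is within distance $7$ of the complement of $\mathcal D$. If $|Z|\le R+7$, then $L(Z)\le2|Z|+O(\log|Z|)\le3R$. Otherwise $Z$ is close to the slit or to the disk around $S$. In both cases $|Z-S|\le|S|-|Z|/4$, so $L(Z)\le-|Z|/8+O(\log|Z|)<0$. This proves the claim.

Given $\eta$, fix $R$ with $C/R\le\min(1,\eta/4\pi)$. If $\operatorname{Im}\sigma\ge\eta$, then (4) gives
$$L(Z_n)\ge L(Z_0)-1+n|\varepsilon|\operatorname{Im}\sigma/4\pi\tag{5}$$
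as long as the polygon stays in $\mathcal D$. By the claim, an orbit with $Z_0\in\mathcal D$ and $L(Z_0)>3R+1$ never leaves $\mathcal D$. Then $L(Z_n)\to\infty$, so $Z_n\to\infty$ and the orbit is attracted.

Set $M(\eta)=3R+3$. Replace $y$ and $y_i$ by their images under a fixed high iterate of $G_*$ and $G_i$. We may then assume that $y$ is in the petal, that its coordinate lies in
$$\mathcal A=\{|\arg Z|<\pi/8,\ \operatorname{Re}Z>R\},$$
that $\operatorname{Re}\phi(y)>M(\eta)$, and that the coordinate $Z_0$ of $y_i$ satisfies $|\Phi(Z_0)-\phi(y)|<2$ for large $i$.

In case (b), both the real and imaginary parts of $\phi(y)$ exceed $M(\eta)$. Hence $\operatorname{Re}(\nu\phi(y))>M(\eta)$ and $L(Z_0)>3R+1$.

In case (c), take $\eta=1$. By (2), the first $N_\varepsilon$ steps stay in $\mathcal A\cap\mathcal D$. By (5), $L(Z_{N_\varepsilon})\to+\infty$ as $i\to\infty$. In both cases $y_i$ is attracted for large $i$.

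**Proof of (a).** Write $n=n_i$, so that $\varepsilon=2\pi i/n+O(n^{-2})$ and $S=n/(2\pi i)+O(1)$. Fix $R$. Choose $j_0$ such that $G_*^{j_0}(y)$ is in the petal, with coordinate in $\mathcal A$. Let $Z_j$ be the coordinate of $G_i^j(y_i)$. For $j_0\le j\le\sqrt n$, (2) gives $Z_j\in\mathcal A$ and $|Z_j|\asymp j$. By induction,
$$Z_j=\frac n{2\pi i}\bigl(1-e^{-2\pi ij/n}\bigr)+O(\log n),\qquad j_0\le j\le n-\sqrt n.$$
Indeed, (3) bounds the error by $O(1+\sum_{j_0\le k<j}1/|Z_k|)$, and the formula gives $|Z_k|\ge\frac12\min(k,n-k)$ for $\sqrt n\le k\le n-\sqrt n$.

At the end of this range, $Z_j\sim-\sqrt n$. Then (2) applies until the first later index $j_1$ with $\operatorname{Re}Z_{j_1}>-R-2$, and $|Z_{j_1}|\le2\sqrt n$. The polygon up to $j_1$ lies in $\mathcal D$ and turns once clockwise around $S$. Along it, $\arg Z$ goes from $(-\pi/8,\pi/8)$ to $(-3\pi/2,-\pi/2)$. So the orbit arrives in one definite repelling petal, adjacent to the initial attracting petal. With the principal branch of the first logarithm at both ends, (4) gives
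$$\Phi(Z_{j_1})+(n-j_1)=\Phi(Z_{j_0})-j_0+(\sigma_i+n)+O(1/R).\tag{6}$$

The right side is bounded. Also $\Phi(Z)=(1+o(1))Z+O(\log|Z|)$ for $R<|Z|\le2\sqrt n$. Taking imaginary parts shows that $Z_{j_1}$ is bounded as $i\to\infty$, and then so is $n-j_1$. Pass to a subsequence on which $G_i^{j_1}(y_i)\to y'$ and $n-j_1=k$ is constant.

Let $\psi_1^{-1}=Z-\gamma_*\log Z+o(1)$ be the Fatou coordinate of the repelling petal, with $\arg Z\in(\pi/2,3\pi/2)$ in the logarithm. Then (6) gives
$$\psi_1^{-1}(y')+k=\phi(y)+\tau+\delta_R,$$
where $\delta_R\to0$ as $R\to\infty$, uniformly over the subsequences. For large $R$ this forces $k>0$. Thus $G_i^n(y_i)\to\psi_1(\phi(y)+\tau+\delta_R)$ along the subsequence. Since $R$ is arbitrary, the full sequence tends to $\psi_1(\phi(y)+\tau)$.

Finally, $\psi_1$ maps an upper half-plane into an attracting petal, and $F_*$ permutes the attracting petals cyclically. Choose $k_0$ so that $\psi=F_*^{k_0}\circ\psi_1$ maps this half-plane into $B$. The asymptotics of the Fatou coordinates show that $\phi(\psi(w))-w$ is bounded on an upper half-plane. ∎

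Let $W$ be the component of $\psi^{-1}(B)$ containing an upper half-plane, and put
$$E=\phi\circ\psi:W\to\mathbb C.$$
Then $W+1=W$ and $E(w+1)=E(w)+1$. Since $\psi$ is unbounded, $W$ is not dense in $\mathbb C$.

## 4. A spiral

The next lemma is in the spirit of [ES], but we need the periodic point to lie on $\partial B$.

**Lemma 4.** *There are $\tilde w\in\partial W$ and $n\ge1$ such that $\psi'(\tilde w)\neq0$ and $\psi(\tilde w)$ is a repelling fixed point of $G_*^n$ whose multiplier is not a positive real number.*

*Proof.* Let $\Sigma=\{\alpha\in\partial W:\psi(\alpha)=z_*\}$. By (F3) and (F7), $\Sigma+\mathbb Z$ is dense in $\partial W$ near every point of $\partial W$ where $\psi'\neq0$. Such points exist because $\partial W$ is uncountable, so $\Sigma\ne\emptyset$. The critical values of $\psi$ lie on critical orbits, so $\psi'\ne0$ on $\Sigma$ by (P).

For $\alpha\in\Sigma$, let $g_\alpha$ be $\psi$ followed by the local inverse of $\psi$ that sends $z_*$ to $\alpha$. This map is univalent on a left half-plane. It satisfies $\psi\circ g_\alpha=\psi$, and by (F7) it sends points of $\partial W$ to $\partial W$.

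In that half-plane, $\psi(w)-z_*\sim C(-w)^{-1/q}$ as $w\to\infty$, with $C\neq0$. Cauchy's estimates give two facts:

* On a smaller left half-plane, $g_\alpha'$ is bounded and tends to $0$ at infinity.
* As $j\to+\infty$, $g_\alpha'(w-j)/|g_\alpha'(w-j)|$ converges locally uniformly to a constant $\theta_\alpha$.

Take $\alpha,\alpha'\in\Sigma$ and a large integer $j$. As the integer $k$ tends to $+\infty$, the maps
$$h_k(w)=g_{\alpha'}\bigl(g_\alpha(w-j)-k\bigr)$$
converge uniformly to $\alpha'$ on a disk around $\alpha'$. So $h_k$ has an attracting fixed point $w_k$, and $w_k\to\alpha'$. This point lies in $\partial W$, because it is the limit of the $h_k$-orbit of $\alpha'$. Since $G_*^{j+k}\circ\psi\circ h_k=\psi$, the point $\psi(w_k)$ is a repelling fixed point of $G_*^{j+k}$ with multiplier $1/h_k'(w_k)$.

Suppose the lemma is false. Then $h_k'(w_k)>0$ for large $k$. Letting $k\to\infty$ gives
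$$\theta_{\alpha'}\,g_\alpha'(\alpha'-j)>0\quad\text{for all large }j.$$
Letting $j\to\infty$ gives $\theta_{\alpha'}=\overline{\theta_\alpha}$. Fix $\alpha$ and put $H=\overline{\theta_\alpha}\,g_\alpha'$. For each $\alpha'\in\Sigma$, the function
$$H(\alpha'+w)-\overline{H(\alpha'+\bar w)}$$
is bounded and holomorphic on a left half-plane, and vanishes at all large negative integers. These zeros violate the Blaschke condition, so the function is identically zero.

If two points of $\Sigma$ had different imaginary parts, the two reflection symmetries would give $H$ a nonzero imaginary period. This is impossible, because $H$ has no zeros and tends to $0$ at infinity. So $\Sigma$ lies on a horizontal line.

By density, $\partial W$ is a straight segment near $\alpha$, and $W$ contains a half-disk centered at $\alpha$. Hence $B$ contains small sectors at $z_*$ of every opening less than $\pi$. As $q\ge3$, one of them contains a repelling direction in its interior. But the Julia set approaches $z_*$ along every repelling direction. This is a contradiction. ∎

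**Lemma 5.** *Given $c\in B$, there are $w_0\in W$, $\eta>0$ and a closed curve $\Gamma$ with nonzero winding number about $i\eta$, such that $E(w_0)\in\phi(c)+\mathbb Z$ and*
$$\psi(u+\tau)\notin K(f_*)\quad\text{for all }\tau\in\Gamma\text{ with }\operatorname{Im}\tau\ge0\tag{7}$$
*whenever $u$ is close enough to $w_0-i\eta$.*

*Proof.* Take $\tilde w$ and $n$ from Lemma 4, and let $\varrho$ be the multiplier. The map $G_*^n$ permutes the external rays landing at $\psi(\tilde w)$. It preserves their cyclic order and the sector containing $B$, so it fixes each ray.

In a linearizing coordinate, the tail of such a ray is invariant under division by $\varrho$. Since $\varrho$ is not positive, the argument changes by the same nonzero amount along each fundamental segment. So the local lift of the ray by $\psi$ winds infinitely often around $\tilde w$.

Choose a subarc of this lift whose endpoints lie vertically below $\tilde w$ and along which $\arg(w-\tilde w)$ changes by $\pm2\pi$. Close it with a vertical segment. The resulting curve $\Gamma'$ winds once around $\tilde w$. For some $\eta>0$, every $w\in\Gamma'$ satisfies
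$$\psi(w)\notin K(f_*)\qquad\text{or}\qquad \operatorname{Im}w<\operatorname{Im}\tilde w-2\eta.$$

By (F3) and (F7), there are points $w_0\in W$ arbitrarily close to $\tilde w$ such that $\psi(w_0)$ is an iterated $G_*$-preimage of $c$. Choose one within distance $\eta$ of $\tilde w$ and in the same component of $\mathbb C\setminus\Gamma'$. Put $\Gamma=\Gamma'-w_0+i\eta$. Then (7) holds for $u=w_0-i\eta$, and by compactness for nearby $u$. ∎

## 5. A surface through the center of $\mathcal H$

From now on, $\mathcal H$ and $p$ are as in Theorem 2. Call the chosen cycle of period $p$ *distinguished*. Label the critical points of the center $c_1,\dots,c_{d-1}$, with repetitions, so that $c_1$ is on the distinguished cycle and $f^l(c_2)=c_1$ for some $l\ge1$. For each $j\ge3$, choose one relation satisfied by the center:

* If $c_j$ is on the distinguished cycle, take $c_j=f^i(c_1)$ with $0\le i<p$.
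* If $c_j$ is on another cycle, take $f^i(c_j)=c_j$ with $i\geq1$.
* Otherwise take $f^i(c_j)=c_{j'}$, where $c_{j'}$ is periodic and $j'\ne2$.

The tuples $a=(f,c_1,\dots,c_{d-1},z)$, consisting of a critically marked $f\in\mathcal P_d$ and a point $z\in\mathbb C$, form a copy of $\mathbb C^d$. We write $f_a$ for the polynomial and $F_a=f_a^p$. Let $X\subset\mathbb C^d$ be defined by the $d-3$ chosen relations and the equation $F(z)=z$. Thus $X$ is defined by $d-2$ equations. It may be singular or reducible. The map $a\mapsto f_a$ is proper and finite-to-one on $X$. Put $X_{\mathcal H}=\{a\in X:f_a\in\mathcal H\}$.

By construction,
$$\text{on }X,\text{ the orbit of each }c_j,\ j\ge3,\text{ meets that of }c_1\text{ or a superattracting cycle.}\tag{8}$$

Define
$$\lambda=F'(z),\qquad v=f^l(c_2),\qquad V=F(v),$$
$$Y=\{a\in X:F(V)=V\},\qquad Y^{r}=\{a\in Y:|F'(V)|>1\}.$$
Every component of $Y$ has dimension at least one, and $c_2$ has a finite orbit on $Y$.

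If $a\in Y$ and either $0<|\lambda(a)|<1$ or $\lambda(a)$ is a root of unity, then (F2) and (8) show that the orbit of $c_1$ is infinite and converges to the cycle of $z$. In particular $f_a\in\mathcal C_d$. By (F1) and (F5),
$$Y\cap\{\lambda=\lambda_0\}\text{ is finite if }0<|\lambda_0|<1\text{ or }\lambda_0\text{ is a root of unity.}\tag{9}$$
For the same reason,
$$Y\cap\{F^2(c_1)=F(c_1)\}\text{ is finite.}\tag{10}$$

### Rescaling

Let $a\in Y^r$. For $b\in\mathbb C^d$ near $a$, the point $V(a)$ continues to a repelling fixed point $x(b)$ of $F_b$. Let $\rho(b)$ be its multiplier and $P_b$ its Poincaré function. Using the local inverse of $P_b$ at $0$, put
$$\xi(b)=P_b^{-1}(V(b)),\qquad \pi_k(b)=\bigl(\lambda(b),\ \rho(b)^k\xi(b)\bigr).$$
Near $a$ we have $Y=X\cap\{\xi=0\}$, and
$$F_b^k(V(b))=P_b\bigl(\rho(b)^k\xi(b)\bigr).\tag{11}$$

**Definition.** A pair $(a,\zeta)\in Y^r\times\mathbb C$ is *reached* if there are $k_i\to\infty$ and $b_i\in X_{\mathcal H}$ with $b_i\to a$ and $\rho(b_i)^{k_i}\xi(b_i)\to\zeta$.

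The next lemma is how we verify membership in $\mathcal H$. It needs no transversality. As before, "attracted" means that $|\lambda|<1$ and the orbit converges to the cycle of $z$.

**Lemma 6.** *Let $a\in Y^r$ be isolated in $Y\cap\{\lambda=\lambda(a)\}$. For every sufficiently small open ball $O\subset\mathbb C^d$ centered at $a$, there is an open disk $\Delta\ni\lambda(a)$ with the following property. Let $C\subset\Delta\times\mathbb C$ be bounded and connected, and assume:*

1. *If $b\in X\cap O$ and $(\lambda(b),\zeta)\in C$, then $c_1(b)$ and $P_b(\zeta)$ are attracted under $f_b$.*
2. *$C$ contains a neighborhood of $(\lambda(a'),\zeta')$ for some reached pair $(a',\zeta')$ with $a'\in O$.*

*Then $C\subset\pi_k(X_{\mathcal H}\cap O)$ for infinitely many $k$.*

*Proof.* Take $O$ so small that $|\rho|\ge r>1$ on $\overline O$, and that $a$ is the only zero of $(\lambda-\lambda(a),\xi)$ in $X\cap\overline O$. By compactness, there are $\Delta$ and $\delta>0$ with $|\xi|\ge\delta$ on $X\cap\partial O\cap\lambda^{-1}(\Delta)$. Since $C$ is bounded, the set
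$$L_k=X\cap\overline O\cap\pi_k^{-1}(C)$$
misses $\partial O$ for large $k$.

The map $\pi_k:L_k\to C$ is proper, hence closed. Its fibers are compact analytic subsets of $O$, hence finite. Apply (F5) to the map $O\to\mathbb C^d$ formed by $\pi_k$ and the $d-2$ equations of $X$. This shows that $\pi_k:L_k\to C$ is also open.

By (8), (11) and assumption 1, $f_b$ is hyperbolic for every $b\in L_k$. So $L_k\cap X_{\mathcal H}$ is open and closed in $L_k$, and its image is open and closed in $C$. By assumption 2, this image is nonempty for infinitely many $k$. ∎

Call $a\in Y^r$ *regular* if $0<|\lambda(a)|<1$ and $\lambda$ is injective on a neighborhood of $a$ in $Y$. By (9), every irreducible component of $Y$ that meets $\{0<|\lambda|<1\}$ is a curve on which $\lambda$ is nonconstant. So all but finitely many points of $Y^r\cap\{0<|\lambda|<1\}$ are regular.

**Corollary 7.** *On the set of pairs $(a,\zeta)$ with $a$ regular and $P_a(\zeta)$ attracted, the property of being reached is locally constant.*

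*Proof.* The point $c_1(a)$ is attracted, and attraction is an open condition. So assumption 1 of Lemma 6 holds for a small ball $O$ and $C=\Delta\times D$, where $D$ is a small disk around $\zeta$. We may assume that $\lambda$ is injective on $Y\cap\overline O$.

Suppose one pair in $(Y\cap O\cap\lambda^{-1}(\Delta))\times D$ is reached, and let $(a'',\zeta'')$ be another. For infinitely many $k$, Lemma 6 gives $b_k\in X_{\mathcal H}\cap O$ with $\pi_k(b_k)=(\lambda(a''),\zeta'')$. Then $\xi(b_k)\to0$, so $b_k\to a''$. Thus $(a'',\zeta'')$ is reached. ∎

## 6. Reaching a parabolic parameter

When $|\lambda(a)|<1$, let $B_a$ be the Fatou component containing $z(a)$. The exact period of $z$ is locally constant on $X\cap\{\lambda\ne1\}$, so it remains $p$ throughout the constructions below.

**Proposition 8.** *There is a reached pair $(a_0,\zeta_0)$ such that $z(a_0)=c_1(a_0)$, the point $a_0$ is isolated in $Y\cap\{\lambda=0\}$, and $\zeta_0$ is joined to $\zeta_0/\rho(a_0)$ by an arc in $P_{a_0}^{-1}(B_{a_0})$.*

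*Proof.* **Step 1: a Böttcher parameter.** Let $X_0$ be an irreducible component of $X\cap\{z=c_1\}$ through the center. It has dimension at least one. The center lies in $Y$, and $X_0\cap Y$ is finite by (10). Since $Y$ is cut out of $X$ by one equation, $X_0$ is a curve.

On $X_0$ write $F(z+h)=z+Ah^m+O(h^{m+1})$, with $m\ge2$ and $A\not\equiv0$. Pass to a connected finite branched cover $\mathcal S$ of the normalization of $X_0$ on which $A$ has a holomorphic $(m-1)$-st root. Let $\mathcal U\subset\mathcal S$ be a component of the preimage of $\mathcal H$ containing a point over the center. It is relatively compact and has nonempty boundary. At a point of $\partial\mathcal U$ the map is not hyperbolic, so $c_2$ is not attracted.

By stability of hyperbolic maps, $v(s)\in B_s$ for all $s\in\mathcal U$. Likewise, a critical point $c_j$, $j\ge3$, that is off the distinguished cycle at the center stays outside the immediate basin of that cycle on $\mathcal U$. It therefore stays off the cycle on $\overline{\mathcal U}$. The other $c_j$, $j\geq 3$, keep their positions on the cycle. So on $\overline{\mathcal U}$, the function $A$ can vanish only when $c_2$ is on the cycle. This happens at finitely many points, all in $\mathcal U$.

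Where $A\neq0$, the chosen root determines an inverse Böttcher map, with maximal univalent extension
$$\chi_s:\{|w|<r(s)\}\to D_s\subset B_s,\qquad F_s(\chi_s(w))=\chi_s(w^m).$$
It is jointly holomorphic on the open set $\{(s,w):|w|<r(s)\}$. Either $r(s)=1$ and $D_s=B_s$, or $r(s)<1$ and $\partial D_s\subset B_s$ contains a critical point $y$ of $F_s$ [M3, §9].

In the second case $y$ has an infinite orbit. All $c_j$ with $j\neq2$ have finite orbits, so $f_s^i(y)=c_2$ for some $0\le i<p$. It follows that $r(s)=1$ on $\partial\mathcal U$. If the second case occurs for $s\in\mathcal U$, then $y$ and $v=f_s^{i+l}(y)$ both lie in $B_s$. So $i+l$ is a positive multiple of $p$, and $v\in F_s(\overline{D_s})\subset D_s$.

Thus $\Theta(s)=\chi_s^{-1}(v(s))$ is defined, bounded and holomorphic on $\mathcal U$ minus a finite set, and it extends to $\mathcal U$. Moreover $|\Theta|\to1$ at $\partial\mathcal U$. Otherwise some $s\in\partial\mathcal U$ would satisfy $v(s)=\chi_s(w)$ with $|w|<1$, and $c_2$ would be attracted. So $\Theta$ is a proper map to the unit disk, and is onto.

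Put $t_k=2^{-1/m^k}$, and choose $s_k\in\mathcal U$ with $\Theta(s_k)=t_{k+1}e^{2\pi i/m}$. For large $k$,
$$v(s_k)=\chi_{s_k}(t_{k+1}e^{2\pi i/m}),\qquad V(s_k)=\chi_{s_k}(t_k).$$
Along a subsequence, $s_k\to s_\infty\in\partial\mathcal U$. Let $a_0\in X$ be the image of $s_\infty$, and let $x$ be the landing point of its internal ray of angle $0$.

**Step 2: $x$ is repelling.** Suppose not. Then $F_{a_0}'(x)=1$ by (F4). By (F2), $c_2$ lies in the immediate basin of the cycle of $x$, and there is no other parabolic cycle. Each component of this immediate basin is fixed by $F_{a_0}$. So $v(a_0)$ and $V(a_0)$ are joined by a path in a parabolic Fatou component.

By (F3) and (F4), we can choose periodic angles $0<\theta_1<1/m<\theta_2<1$ whose internal rays land at distinct repelling points. Add an external ray at each landing point. The closure of these four rays is a Jordan curve on the sphere that misses the path. By (F4), the curve moves continuously with $s$. So for large $k$ it does not separate $v(s_k)$ from $V(s_k)$.

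However, the internal rays of angles $0$ and $1/m$ in $D_{s_k}$ leave $z$ on opposite sides of the curve. They never meet it again, because their forward images have angle $0$, and those of the rays of angles $\theta_1,\theta_2$ never do. So the curve does separate $v(s_k)$ from $V(s_k)$, a contradiction.

**Step 3: conclusion.** The closed ray of angle $0$ now moves continuously, so $V(a_0)=x$ and $a_0\in Y^r$. Fix $j$ so large that the tail of this ray beyond $t_j$ lies in a linearizing neighborhood of $x$, for all $s$ near $s_\infty$. Then
$$\rho(s_k)^k\xi(s_k)=\rho(s_k)^jP_{s_k}^{-1}(\chi_{s_k}(t_j))\longrightarrow \rho(a_0)^jP_{a_0}^{-1}(\chi_{s_\infty}(t_j))=:\zeta_0.$$
So $(a_0,\zeta_0)$ is reached. The required arc is $\rho(a_0)^jP_{a_0}^{-1}(\chi_{s_\infty}([t_j,t_{j+1}]))$.

Finally, let $a\in Y$ be near $a_0$ with $\lambda(a)=0$. Some $c_j$ lies on the cycle of $z(a)$, and by continuity it must also lie on the cycle at $a_0$. By Step 1, either $j=1$ or the relation for $c_j$ is $c_j=f^i(c_1)$ with $i<p$. In both cases $F^2(c_1)=F(c_1)$ at $a$. By (10), $a_0$ is isolated. ∎

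We now move the multiplier to the unit circle.

**Proposition 9.** *There are a root of unity $\omega$ and a continuous map $\mu\mapsto(a_\mu,\zeta_\mu)\in Y^r\times\mathbb C$, defined for $\mu$ near $\omega$, such that:*

1. *$\lambda(a_\mu)=\mu$, and $(a_\mu,\zeta_\mu)$ is reached whenever $|\mu|<1$.*
2. *$P_{a_\omega}(\zeta_\omega)$ is an iterated preimage of $c_1(a_\omega)$.*
3. *$f_{a_\omega}$ lies in $\mathcal C_d$, satisfies (P) at $z(a_\omega)$, and has no other indifferent cycle.*

*Proof.* **Step 1: a regular starting point.** Let $D$ be a small connected open neighborhood of the arc in Proposition 8. Choose a ball $O$ around $a_0$ so small that, for $b\in X\cap\overline O$,
$$c_1(b)\in B_b,\qquad P_b(D)\subset B_b,\qquad \zeta_0/\rho(b)\in D.$$
Apply Lemma 6 with $C=\Delta\times D$. Choose $\lambda_1\in\Delta$, with $0<|\lambda_1|<1$, such that all points of $Y^r$ over $\lambda_1$ are regular. For infinitely many $k$ there is $b_k\in X_{\mathcal H}\cap O$ with $\pi_k(b_k)=(\lambda_1,\zeta_0)$. A limit point $a_1$ of the $b_k$ is regular, and $(a_1,\zeta_0)$ is reached.

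Let $\mathcal T$ be the component of $P_{a_1}^{-1}(B_{a_1})$ containing $D$. By Corollary 7, $(a_1,\zeta)$ is reached for every $\zeta\in\mathcal T$. Multiplication by $\rho(a_1)$ permutes the components of the preimage of the Fatou set under $P_{a_1}$. Since $\mathcal T$ contains $\zeta_0$ and $\zeta_0/\rho(a_1)$, we get $\rho(a_1)\mathcal T=\mathcal T$, and hence $0\in\partial\mathcal T$.

By (F3) and (F7), $P_{a_1}(\mathcal T)$ contains an iterated $F_{a_1}$-preimage of $c_1$. Multiplying by a power of $\rho(a_1)$, we find $\zeta'\in\mathcal T$ with $P_{a_1}(\zeta')=c_1$. The points $y_N=P_{a_1}(\zeta'/\rho(a_1)^N)$ satisfy
$$F_{a_1}^N(y_N)=c_1,\qquad |y_N-x(a_1)|=O(|\rho(a_1)|^{-N}).$$

**Step 2: the minimum principle.** Let $Y_1$ be an irreducible component of $Y$ through $a_1$. On this curve, $x=V$ and $\rho=F'(V)$ are globally defined. Fix
$$1<r_1<r_2<r_3<|\rho(a_1)|.$$
The set $Y_1\cap\{|\lambda|\le1\}$ is the closure of $Y_1\cap\{0<|\lambda|<1\}$, which lies over $\mathcal C_d$. So
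$$Y_2=Y_1\cap\{|\lambda|\le1,\ |\rho|\ge r_1\}$$
is compact. Choose $\delta>0$ such that, for all $a\in Y_2$:

* $|c_1-x|\ge\delta$;
* the local inverse $P_a^{-1}$ is defined on $\{|y-x|<\delta\}$;
* if $|\rho|=r_1$, then $|F(y)-x|\le r_2|y-x|$ on that disk.

Fix $N$ with $(r_2/r_3)^N<\delta$ and $|y_N-x(a_1)|<r_3^{-N}$. Let $\widehat Y$ be the normalization of an irreducible component, through $(a_1,y_N)$, of the curve
$$\{(a,y)\in Y_1\times\mathbb C:F_a^N(y)=c_1(a)\}.$$
It is finite and proper over $Y_1$. Let $\Omega\subset\widehat Y$ be a component, containing a point over $(a_1,y_N)$, of the open set
$$\{|\lambda|<1,\quad |\rho|>r_1,\quad |y-x|<r_3^{-N}\}.$$
Its closure is compact, and its boundary is nonempty.

No point of $\overline\Omega$ has $|\rho|=r_1$. At such a point we would have
$$|c_1-x|=|F^N(y)-x|\le(r_2/r_3)^N<\delta.$$
Also $y\neq x$ on $\overline\Omega$, because $c_1\ne x$. So $|y-x|$ attains its minimum over $\overline\Omega$ at a boundary point. At that point $|y-x|<r_3^{-N}$ and $|\rho|>r_1$, which forces $|\lambda|=1$.

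Near this point, $\{|\lambda|<1\}$ is a finite union of sectors, and one of them lies in $\Omega$. On its boundary, choose a nearby point where $\lambda$ is a local coordinate and takes a value $\omega$ that is a root of unity of order $q\ge3$. Let $(a_\mu,y_\mu)$ be the corresponding local parametrization by $\mu=\lambda$, and put $\zeta_\mu=P_{a_\mu}^{-1}(y_\mu)$.

**Step 3: verification.** Removing the finitely many nonregular points leaves $\Omega$ connected. On what remains, $y$ is attracted, because it is a preimage of $c_1$. The pair $(a,P_a^{-1}(y))$ is reached at the starting point, where it equals $(a_1,\zeta'/\rho(a_1)^N)$. By Corollary 7 it is reached throughout. This proves assertion 1 for $\mu$ close to $\omega$. Assertion 2 holds by construction.

At $a_\omega$, the point $c_1$ lies in the parabolic basin, $c_2$ falls on a repelling cycle, and (8) holds. So no critical orbit contains $z$. By (F2), there is only one cycle of petals and no other indifferent cycle. This proves assertion 3. ∎

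## 7. Proof of Theorem 2

Write $a_*=a_\omega$, $\zeta_*=\zeta_\omega$ and $f_*=f_{a_*}$, and apply §§3–4 to $f_*$. Fix a point $c\in B$ on the forward orbit of $c_1$. By Proposition 9, there is $j_*$ such that the entire functions
$$Q_b=f_b^{j_*}\circ P_b$$
satisfy $Q_*(\zeta_*)=c$, where $Q_*=Q_{a_*}$. Take $w_0$, $\eta$ and $\Gamma$ from Lemma 5 for this $c$.

### Step 1: trapped pairs

Call $(\tau,u)\in\mathbb H\times\mathbb C$ *trapped* if the sequence
$$u_0=u,\qquad u_{j+1}=E(u_j+\tau)$$
is defined up to some index $j$ for which $\operatorname{Im}u_j>M(\eta')$, for some $0<\eta'<\operatorname{Im}\tau$. This condition is open, and invariant under $u\mapsto u\pm1$. Applying Proposition 3(a) $j$ times and then 3(b) gives:

**(T)** *Suppose $(\tau,\phi(y))$ is trapped, $f_i\to f_*$, $y_i\to y$, and $\sigma(f_i)+n_i\to\tau$ with integers $n_i\to+\infty$. Then $y_i$ is attracted for large $i$.*

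**Claim.** *The pair $(\tau,\phi(c))$ is trapped for every $\tau\in\mathbb H$.*

Put $w_1(\tau)=\phi(c)+\tau$ and $w_{j+1}(\tau)=E(w_j(\tau))+\tau$. Recall that $E(w)-w$ is bounded on an upper half-plane. So when $\operatorname{Im}\tau$ is large, all $w_j(\tau)$ are defined and $\operatorname{Im}w_j(\tau)\ge j\operatorname{Im}\tau/2$.

We show by induction that $w_j(\mathbb H)\subset W$. Assume this for smaller indices, so that $w_j$ is holomorphic on $\mathbb H$. Given $\tau\in\mathbb H$, apply Proposition 3(a) $j$ times to the orbit of $c_1$ under the maps $f_{a_\mu}$ with $\sigma=\tau-n$, as $n\to\infty$. These maps lie in $\mathcal C_d$, so $\psi(w_j(\tau))\in K(f_*)$.

The function $\psi\circ w_j$ is nonconstant. Its image is therefore a connected open subset of $K(f_*)$. This image meets $B$, so it lies in $B$. Hence $w_j(\mathbb H)\subset W$.

Since $W$ is periodic and not dense, the functions $e^{2\pi iw_j}$ omit a fixed open set and form a normal family. They tend to $0$ where $\operatorname{Im}\tau$ is large, hence on all of $\mathbb H$. So $\operatorname{Im}w_j(\tau)\to+\infty$, which proves the claim.

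### Step 2: a path into the loop

By Proposition 3(c), there are an open disk $D\ni\zeta_*$, a number $T$ and a neighborhood of $a_*$ in $X$ on which
$$\operatorname{Re}\sigma(f_b)\le0,\ \ \operatorname{Im}\sigma(f_b)\ge T\quad\Longrightarrow\quad c_1(b)\text{ and all points of }Q_b(D)\text{ are attracted.}\tag{12}$$

Let $A\subset W$ be the union of a high closed upper half-plane and a path joining it to $w_0$. Then $\operatorname{Im}E$ is bounded below on $A$. Increase $T$ so that $T>\max(1,\eta)$, so that $\phi(c)+iT\in A$, and so that every pair $(iT,w-iT)$ with $w\in A$ is trapped. The last condition holds for large $T$ because $u_2=E(E(w)+iT)$ then has imaginary part greater than $M(1)$.

The pairs $(it,w_0-it)$ with $\eta\le t\le T$ are also trapped. This follows from the claim, since $E(w_0)\in\phi(c)+\mathbb Z$. We obtain a path $(\tau(t),u(t))$, $0\le t\le1$, of trapped pairs from $(iT,\phi(c))$ to $(i\eta,w_0-i\eta)$.

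Lift $u(t)$ by $\phi$ to a path $y(t)$ in $B$ starting at $c$. To do this, lift $u(t)+n$ into the petal for a large $n$, and pull back by the branched covering $G_*^n:B\to B$.

The postcritical set is closed and discrete in $B$. Perturb $y(t)$ slightly so that it avoids this set. We can keep the pairs $(\tau(t),\phi(y(t)))$ trapped, keep $y(0)\in Q_*(D)$, and keep (7) valid for $u$ near $\phi(y(1))$. By (F6), the perturbed path lifts by $Q_*$ to a path $\zeta(t)$ with $\zeta(0)\in D$.

Choose an open disk $U\Subset B$ around $y(1)$ such that, for all $u\in\phi(\overline U)$, (7) holds and $(i\eta,u)$ is trapped. Choose a closed disk $D'$ around $\zeta(1)$ with $Q_*(D')\subset U$. The set
$$\mathcal K=\{(\tau(t),\zeta(t)):0\le t\le1\}\ \cup\ (\{i\eta\}\times D')$$
is compact and connected. By (T), the claim and compactness, for all $b\in X$ close enough to $a_*$ and all integers $n\ge0$,
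$$(\sigma(f_b)+n,\zeta)\in\mathcal K\quad\Longrightarrow\quad c_1(b)\text{ and }Q_b(\zeta)\text{ are attracted.}\tag{13}$$

### Step 3: the barrier

By (7), Proposition 3(a) and compactness, $f_*$ has an open neighborhood $\mathcal N_*$ in $\mathcal P_d$ such that, for $f\in\mathcal N_*$ and integers $n\ge0$,
$$\sigma(f)+n\in\Gamma,\ \ \operatorname{Im}\sigma(f)\ge0\quad\Longrightarrow\quad U\cap K(f)=\emptyset.\tag{14}$$

Apart from the $p$ points of the parabolic cycle, every fixed point of $f_*^p$ is attracting or repelling. Let $n'$ be the number of attracting ones. All the fixed points are simple, since $\omega\ne1$. After shrinking $\mathcal N_*$, the map $f^p$ has $n'+p$ non-repelling fixed points if $|\lambda(f)|\le1$, and $n'$ otherwise. By Proposition 9, $\mathcal H$ meets $\mathcal N_*\cap\{|\lambda|<1\}$. So $n_{\mathcal H}=n'+p$, and
$$\mathcal H^+\cap\mathcal N_*\subset\{|\lambda|\le1\}.\tag{15}$$

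### Step 4: maps of $\mathcal H$ inside the barriers

By (9), Lemma 6 applies at $a_*$. Choose its ball $O$ so small that (12) and (13) hold on $X\cap O$, and so that $f_b\in\mathcal N_*$ and $Q_b(D')\subset U$ for all $b\in\overline O$. Let $\Delta$ be the resulting disk.

For a large integer $n_0$, consider the set of pairs $(\sigma,\zeta)$
$$\bigl(\{\operatorname{Re}\sigma\le-n_0,\ \operatorname{Im}\sigma\ge T\}\times D\bigr)\ \cup\ \bigcup_{n\ge n_0}\bigl(\mathcal K-(n,0)\bigr).$$
It is connected, since each translate of $\mathcal K$ meets the first set. Let $C$ be its image under the substitution $\lambda=\omega\exp(-2\pi i/(q^2\sigma))$. For large $n_0$, $C$ is a bounded connected subset of $\Delta\times\mathbb C$.

Assumption 1 of Lemma 6 holds by (12) and (13). Assumption 2 holds for a pair $(a_\mu,\zeta_\mu)$ from Proposition 9, where $\mu$ is close to $\omega$ and its phase satisfies $\operatorname{Re}\sigma<-n_0$ and $\operatorname{Im}\sigma>T$. Hence there is a *single* integer $k$ with
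$$C\subset\pi_k(X_{\mathcal H}\cap O).$$

Fix $\zeta\in D'$. For every $n\ge n_0$ we get $b_n\in X_{\mathcal H}\cap O$ with
$$\sigma(f_{b_n})=i\eta-n,\qquad \rho(b_n)^k\xi(b_n)=\zeta.$$
Pass to a subsequence with $b_n\to b\in\overline O$, and put $g_n=f_{b_n}$ and $g=f_b$. Then $\lambda(g)=\omega$, so $g\in\partial\mathcal H$ and $\sigma(g)=\infty$. Different values of $\zeta$ give different points $b$, because $\rho(b)^k\xi(b)=\zeta$. So we obtain uncountably many maps $g$.

### Step 5: separation

Put $m_0=l+p+kp+j_*$. By (11),
$$g^{m_0}(c_2(b))=Q_b(\zeta)\in U.$$
Choose a neighborhood $\mathcal N\subset\mathcal N_*$ of $g$ in which every map has a critical point whose $m_0$-th iterate lies in $U$.

If $f\in\mathcal H^+\cap\mathcal N$, this iterate belongs to $K(f)$. So (14) and (15) show that
$$\sigma(\mathcal H^+\cap\mathcal N)\cap(\Gamma-n)=\emptyset\qquad\text{for all }n\ge0.$$

Let $\Omega_0$ be the component of $\widehat{\mathbb C}\setminus\Gamma$ containing $i\eta$. It is bounded, because $\Gamma$ has nonzero winding number about $i\eta$. By continuity, $\sigma$ maps the component of $\mathcal H^+\cap\mathcal N$ containing $g_n$ into $\Omega_0-n$. Along a sufficiently sparse subsequence these translates are pairwise disjoint, and none contains $\sigma(g)=\infty$. Therefore $g$ and the maps $g_n$ lie in pairwise distinct components of $\mathcal H^+\cap\mathcal N$. ∎

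## References

[BOPT] A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin, *The main cubioid*, Nonlinearity 27 (2014).

[Br] K. Bromberg, *The space of Kleinian punctured torus groups is not locally connected*, Duke Math. J. 156 (2011).

[C] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.

[CWY] J. Cao, X. Wang, Y. Yin, *Boundaries of capture hyperbolic components*, arXiv:2206.07462.

[D] A. Douady, *Does a Julia set depend continuously on the polynomial?*, Proc. Sympos. Appl. Math. 49 (1994).

[DH] A. Douady, J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–85.

[ES] A. Eremenko, S. van Strien, *Rational maps with real multipliers*, Trans. Amer. Math. Soc. 363 (2011).

[GM] L. Goldberg, J. Milnor, *Fixed points of polynomial maps, Part II*, Ann. Sci. École Norm. Sup. 26 (1993).

[GWW] Y. Gao, X. Wang, Y. Wang, *Boundaries of the bounded hyperbolic components of polynomials*, arXiv:2504.16496.

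[La] P. Lavaurs, *Systèmes dynamiques holomorphes: explosion de points périodiques paraboliques*, thesis, Orsay, 1989.

[Lu] Y. Luo, *On geometrically finite degenerations I: boundaries of main hyperbolic components*, 2021.

[M1] J. Milnor, *Hyperbolic component boundaries: nasty or nice?*, lecture slides, Stony Brook, April 2, 2014; and *Hyperbolic component boundaries*, lecture slides, Gyeongju, August 23, 2014.

[M2] J. Milnor, *Hyperbolic components*, with an appendix by A. Poirier, arXiv:1205.2668.

[M3] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.

[O] R. Oudkerk, *The parabolic implosion for $f_0(z)=z+z^{\nu+1}+O(z^{\nu+2})$*, thesis, Warwick, 1999.

[RY] P. Roesch, Y. Yin, *Bounded critical Fatou components are Jordan domains, for polynomials*, arXiv:0909.4598.

[S] M. Shishikura, *Bifurcation of parabolic fixed points*, in The Mandelbrot Set, Theme and Variations, Cambridge University Press, 2000.

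[T] Tan Lei, *Similarity between the Mandelbrot set and Julia sets*, Comm. Math. Phys. 134 (1990).

[W] Y. Wang, *Local connectivity of the filled Julia set bundle over the Mandelbrot set*, arXiv:2610.11793.

[Z] R. Zhang, *Parabolic implosion in the parameter space of cubic polynomials*, arXiv:2508.16430.
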